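\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,booktabs,hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{fact}[theorem]{Fact}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{notation}[theorem]{Notation}

\newcommand{\E}{\mathbf{E}}
\newcommand{\Prob}{\mathbf{Pr}}
\newcommand{\Var}{\mathbf{Var}}
\newcommand{\zo}{\{0,1\}}
\newcommand{\eps}{\varepsilon}
\newcommand{\SQC}{\mathrm{SQC}}
\newcommand{\Bulk}{\mathrm{Bulk}}
\newcommand{\size}{\mathrm{size}}
\newcommand{\bx}{\boldsymbol{x}}
\newcommand{\bi}{\boldsymbol{i}}
\newcommand{\bT}{\boldsymbol{T}}
\newcommand{\bG}{\boldsymbol{G}}
\newcommand{\bD}{\boldsymbol{D}}
\newcommand{\bpi}{\boldsymbol{\pi}}
\newcommand{\low}{^{\le t}}

\title{Monotone DNFs Are Hard to Learn\\ from Statistical Queries}
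\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We consider the problem of learning a monotone DNF formula under the uniform
distribution on $\zo^n$. Formulas of polynomial size have been known since 1990
to be learnable in time $n^{O(\log n)}$, and whether polynomial time is possible
is a long-standing question. In the statistical query (SQ) model, which captures
the known general algorithms, superpolynomial lower bounds were available for
monotone formulas of depth three, but not of depth two.

We settle the question for SQ algorithms. Learning $n$-term monotone DNFs has SQ
complexity $n^{\Omega(\log n/(\log\log n)^3)}$, even when the goal is only to
reach error $1/2-n^{-c/\log\log n}$. The exponent is optimal up to the factor
$(\log\log n)^3$. For formulas with $n^{O(\log\log n)}$ terms, a quasipolynomial
lower bound holds already at advantage $O(\log n/\sqrt n)$, the order of
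advantage that is easy to obtain for every monotone function.

The hard formulas are ORs of small, rarely satisfied juntas. We shape the
low-degree Fourier coefficients of these juntas by adapting the random
constructions that De, Nadimpalli and Servedio used to approximate convex sets
by polytopes.
\end{abstract}

\setcounter{tocdepth}{2}
\tableofcontents

\section{Introduction}

Monotone DNF formulas have been studied for as long as PAC learning itself.
Valiant \cite{Val84} showed how to learn them with membership queries. From
random examples under arbitrary distributions, they are as hard to learn as
general DNFs \cite{KLPV87}. Attention has therefore centered on random examples
under the \emph{uniform} distribution, where monotonicity is a real help: the
influence of each variable is a degree-one Fourier coefficient, so the learner
can find the variables that matter.

In this setting Verbeurgt \cite{Ver90} learns $s$-term DNFs to error $\eps$ in
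time $n^{O(\log(s/\eps))}$. Work of Bshouty and Tamon \cite{BT96}, Servedio
\cite{Ser04} and Feldman \cite{Fel12} takes advantage of monotonicity; in
particular, monotone DNFs with $2^{O(\sqrt{\log n})}$ terms can be learned to
constant error in polynomial time \cite{Ser04}. The same is true of monotone
functions with polynomial-size decision trees \cite{OS07}, and there are
polynomial-time algorithms for random monotone DNFs \cite{Sel08,JLSW11}. For
worst-case monotone DNFs with $n$ terms, the best bound remains
$n^{O(\log n)}$.

We study this problem in Kearns's statistical query model \cite{Kea98}.

\begin{definition}
A \emph{statistical query} to $f:\zo^n\to\zo$ is a function
$\phi:\zo^n\times\zo\to[-1,1]$. An oracle of \emph{tolerance} $\tau$ may answer
with any number within $\tau$ of $\E[\phi(\bx,f(\bx))]$, where $\bx$ is uniform.
An \emph{SQ algorithm} makes such queries and outputs a hypothesis
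$h:\zo^n\to[0,1]$, whose \emph{error} is $\E|h(\bx)-f(\bx)|$.
\end{definition}

The algorithm may be adaptive, randomized and computationally unbounded, and
$h$ need not be a DNF. Our question is the following.

\begin{quote}
Can polynomial-size monotone DNFs be learned under the uniform distribution
from polynomially many statistical queries of inverse-polynomial tolerance?
\end{quote}

\subsection{Motivation}

There are two reasons to ask the question in this form.

\begin{itemize}
\item \textbf{The Known Algorithms Are Statistical.} The worst-case algorithms
of \cite{Ver90,BT96,Ser04,OS07,Fel12} use their examples only to estimate
probabilities and Fourier coefficients. A negative answer shows that no
refinement of these methods runs in polynomial time. It also rules out
evolvability in the sense of Valiant \cite{Val09}.

\item \textbf{The Known Lower Bounds Miss This Class.} General DNFs are hard for
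SQ algorithms because they include parities of $\log n$ variables
\cite{BFJ94}, but parities are not monotone. The closest earlier work is that of
Feldman, Lee and Servedio \cite{FLS11}. They proved superpolynomial SQ lower
bounds for monotone formulas of depth three at inverse-polylogarithmic error,
and of depth four at error $1/2-o(1)$, leaving depth two open. The lower bound
of Blum, Burch and Langford \cite{BBL98} uses monotone DNFs with more terms than
the learner has queries. The cryptographic lower bounds of \cite{DLM09} use
deeper circuits, and the SQ lower bounds of \cite{DFT15} concern agnostic
learning.
\end{itemize}

We know of no earlier superpolynomial SQ lower bound for learning
polynomial-size monotone DNFs under the uniform distribution without noise.

\begin{notation}
We write $\SQC(n,s,\eps)$ for the least $Q$ such that some SQ algorithm, using
at most $Q$ queries of tolerance $1/Q$, achieves error at most $\eps$ with
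probability at least $2/3$ on every $s$-term monotone DNF over $n$ variables.
\end{notation}

\section{Overview of Results and Techniques}

Table~\ref{tab:results} compares our lower bounds with the known algorithms.

\begin{table}[h]
\centering
\renewcommand{\arraystretch}{1.3}
\begin{tabular}{@{}llll@{}}
\toprule
Number of terms & Error & Upper Bound & Lower Bound\\
\midrule
$n$ & $0.1$ & $n^{O(\log n)}$ \cite{Ver90} &
 $n^{\Omega(\log n/(\log\log n)^3)}$\\
$2^{O(\sqrt{\log n})}$ & $0.1$ & $n^{O(1)}$ \cite{Ser04} & ---\\
$2^{\omega(\sqrt{\log n}\,(\log\log n)^{3/2})}$ & $0.1$ & --- & $n^{\omega(1)}$\\
Any & $\frac12-\frac{c\log n}{\sqrt n}$ & $n^{O(1)}$ \cite{OW13} & ---\\
$n^{O(\log\log n)}$ & $\frac12-\frac{C\log n}{\sqrt n}$ & --- &
 $n^{\Omega(\log n/\log\log n)}$\\
\bottomrule
\end{tabular}
\caption{Bounds on $\SQC$. Here $c$ is a small constant and $C$ a large one. The
lower bounds follow from Theorem~\ref{thm:main} and Corollary~\ref{cor:size};
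the last one is stated for infinitely many $n$.}
\label{tab:results}
\end{table}

\subsection{Overview of Lower Bounds}

Our main result answers the question in the negative.

\begin{theorem}[Informal version of Corollary~\ref{cor:size}]
For $s\le n$, even weakly learning $s$-term monotone DNFs has SQ complexity
$s^{\Omega(\log s/(\log\log s)^3)}$.
\end{theorem}

\paragraph{Hiding a Partition.}
The learner can always identify the influential variables, so we make no attempt
to conceal them. What we conceal is how they are grouped. We split $n$ variables
at random into $N=2^L$ blocks of size $m=L^6$. The target is the OR of $N$
copies, one per block, of a monotone DNF $g$ that accepts with probability about
$1/N$.

Suppose that up to degree $t$ the Fourier coefficients of $1-g$ match those of
the exponential of a linear function of the Hamming weight. A product of such
exponentials does not depend on the partition. A query can then learn about the
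partition only by guessing $t+1$ variables from a common block, which leads to a
lower bound of $N^{\Omega(t)}$. This use of moment matching follows the pattern
of \cite{BFJ94,DKS17}. The difficulty is to find a \emph{small monotone DNF} with
the required coefficients.

\subsection{Overview of the Construction}

\begin{theorem}[Informal version of Theorem~\ref{thm:gadget}]
There is such a gadget $g$ with $2^{O(L\log L)}$ terms, for
$t=\Theta(L/\log L)$.
\end{theorem}

\paragraph{Rare Juntas and Random Approximators.}
The design comes from the work of De, Nadimpalli and Servedio \cite{DNS23} on
approximating convex sets in Gaussian space. They approximate $\ell_p$ balls by
intersecting many juntas, each of which rarely fails, and they control each
junta to small error \emph{relative} to its failure probability. They
approximate the Euclidean ball with only $2^{O(\sqrt n)}$ facets, using a random
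polytope of Nazarov \cite{Naz03} whose acceptance probability is an explicit
function of the norm of the input. The Boolean form of that construction is
Talagrand's random DNF \cite{Tal96}, with which O'Donnell and Wimmer
\cite{OW07} approximated majority. We use both devices, with a different aim:
the random formulas serve to cancel Fourier coefficients.

\paragraph{A Linear Profile.}
Since $g$ is rarely satisfied, our goal is essentially that $g$ look
\emph{linear} up to degree $t$. Independent random terms cannot do this. A term
of width $w$ accepts with probability proportional to $u^w$, where $u$ is the
normalized Hamming weight, and this function is convex. But if we AND the term
with a random DNF of width $aw$, the acceptance probability becomes proportional
to
\[
u^w\bigl(1-e^{-\mu u^{aw}}\bigr),
\]
and the second factor saturates. We show that for $a=O(\log L)$ a nonnegative
mixture of these functions is linear up to a tiny error. The economy of the
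random DNF is essential. A majority function as steep as $u^w$ has $\Omega(L^2)$
variables, and its exact DNF would be larger than the lower bound we seek.

\paragraph{High Precision from Wide Terms.}
Sampling from the mixture leaves errors of size $1/\mathrm{poly}(N)$ in the
Fourier coefficients, which a learner could detect. We remove them in $L$ rounds.
Each round adds a few terms, wider than those of the previous round, from a
distribution tilted against the current error. Adding terms can only increase
$g$, so the first round leaves room in advance for all the later ones.

\subsection{Discussion}

Our lower bounds are unconditional, but they apply only to SQ algorithms. They
do not exclude a polynomial-time algorithm that uses individual examples in some
other way. Can hardness for all algorithms be derived from a standard assumption,
such as the hardness of learning juntas?

We also leave a gap of $(\log\log s)^3$ in the exponent. One factor arises
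because the gadget has polylogarithmically many variables, and two come from the
width ratio $a$. Finally, one can ask the analogous question in Gaussian space:
is there a superpolynomial SQ lower bound for learning intersections of $n$
halfspaces without noise?

\section{Preliminaries}

\subsection{Basic Notation and Terminology}

Random objects are set in boldface. A \emph{term} is an AND of unnegated
variables, and the \emph{size} of a monotone DNF is its number of terms. The
Hamming weight of $x$ is $|x|$. Norms and inner products of functions on a cube,
and expectations with no subscript, refer to a uniform input.

We use the Fourier basis $\chi_S(x)=\prod_{i\in S}(2x_i-1)$; see \cite{OD14}.
For a function $\xi$ we write $\xi\low=\sum_{|S|\le t}\widehat\xi(S)\chi_S$, so
$\|\xi\low\|_2\le\|\xi\|_2$.

\paragraph{Setting Parameters.}
Throughout, $L$ is a sufficiently large integer, and asymptotic notation hides
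absolute constants. We set
\[
N:=2^L,\qquad m:=L^6,\qquad M:=N^{1/40},\qquad w:=2L+1,
\]
and let $t$ be the largest integer with $(m+1)^t\le M$. Thus
$t=\Theta(L/\log L)$. At most $M$ subsets of $[m]$ have size at most $t$, so
every polynomial $p$ of degree at most $t$ on $\zo^m$ satisfies
\begin{equation}\label{eq:sup}
\|p\|_\infty\le\sqrt M\,\|p\|_2 .
\end{equation}

\subsection{Hamming Weight and Random Terms}

For $x\in\zo^m$ define
\[
u(x):=1+\frac{2|x|-m}{m+2}\in(0,2),\qquad
\ell(x):=1+2w\,(u(x)-1),\qquad
\beta:=\frac{m+2}{2m+2}.
\]
Then $|\ell|\le5L$, $\beta\ge1/2$ and $\beta u(x)=(|x|+1)/(m+1)$. Let $\Bulk$ be
the set of $x$ with $|u(x)-1|\le1/(4L^2)$.

\begin{fact}\label{fact:u}
For $0\le k\le L^3$ we have $\E[u^k]\le2$. For $0\le k\le L^2$ we have
$1/2\le u^k\le2$ on $\Bulk$. Moreover, $\Prob[\bx\notin\Bulk]\le N^{-10}$.
\end{fact}

\begin{proof}
First, $\E[u^k]\le\E[e^{k(u-1)}]\le e^{k^2/(2m)}\le2$. The second statement is
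immediate. Hoeffding's inequality bounds the last probability by
$2e^{-m/(32L^4)}=2e^{-L^2/32}$.
\end{proof}

\begin{definition}
Put $x_0:=1$. A \emph{random $W$-term} is
$\bT(x)=x_{\bi_1}\cdots x_{\bi_W}$, where the indices are independent and uniform
in $\{0,1,\dots,m\}$.
\end{definition}

\begin{fact}\label{fact:term}
For every $x$ we have $\Prob_{\bT}[\bT(x)=1]=(\beta u(x))^W$. If $W\le L^2$, then
$\E_{\bT}\bigl[(\E_{\bx}\bT(\bx))^2\bigr]\le2\cdot4^{-W}$.
\end{fact}

\begin{proof}
The first statement follows from independence. Call position $j$ \emph{wasted}
if $\bi_j\in\{0,\bi_1,\dots,\bi_{j-1}\}$. Given the earlier indices, this has
probability at most $W/m$. Each wasted position multiplies $(\E_{\bx}\bT)^2$ by
$4$, so the expectation is at most $4^{-W}(1+3W/m)^W\le2\cdot4^{-W}$.
\end{proof}

\part{The Gadget}

The goal of this part is the following theorem. Let
\[
\rho_0:=\frac{\ln2}{N}\qquad\text{and}\qquad
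\sigma^*(x):=e^{-\rho_0\ell(x)} .
\]

\begin{theorem}\label{thm:gadget}
There is a monotone DNF $g$ over $m$ variables, of size $2^{O(L\log L)}$, such
that $\E[g]\le48/N$ and
\[
\bigl\|(1-g-\sigma^*)\low\bigr\|_2\le N^{-2t}.
\]
\end{theorem}

Section~\ref{sec:tools} develops two tools for sampling formulas with prescribed
Fourier coefficients. Section~\ref{sec:profile} constructs a mixture with a
linear profile, and Section~\ref{sec:gadget} combines these ingredients.

\section{Generic Tools for Random Formulas}\label{sec:tools}

\subsection{From Intensities to Formulas}

\begin{definition}
An \emph{intensity} is a finite measure $\nu$ on the countable set of monotone
DNF formulas over $m$ variables. We associate with it
\[
\Lambda_\nu(x):=\int C(x)\,d\nu(C),\qquad
V(\nu):=\int(\E C)^2\,d\nu(C),\qquad
Z(\nu):=\int\size(C)\,d\nu(C).
\]
We call $\Lambda_\nu$ the \emph{profile} of $\nu$.
\end{definition}

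All three quantities are linear in $\nu$. The next lemma says that we can
subtract a small profile from a Boolean function, approximately and on low
degrees, by deleting the satisfying assignments of a monotone DNF.

\begin{lemma}[Sampling]\label{lem:sample}
Let $\nu$ be an intensity with profile $\Lambda$, and let $\sigma:\zo^m\to\zo$.
There is a monotone DNF $G$ with $\size(G)\le4Z(\nu)$ and $\E[G]\le4\E[\Lambda]$
such that
\[
\bigl\|(\sigma(1-G)-\sigma+\Lambda)\low\bigr\|_2
\le2\sqrt{M\,V(\nu)}+\|\Lambda\|_4^2+\Prob[\sigma=0]^{1/4}\,\|\Lambda\|_4 .
\]
\end{lemma}

\begin{proof}
Let $\bG$ be the OR of the formulas in a Poisson process with intensity $\nu$.
Its expected size is $Z(\nu)$, and
$\Prob_{\bG}[\bG(x)=0]=e^{-\Lambda(x)}\ge1-\Lambda(x)$ for every $x$. Write
$I(x,y):=\int C(x)C(y)\,d\nu(C)$. Then
\[
\Prob_{\bG}[\bG(x)=\bG(y)=0]=e^{-\Lambda(x)-\Lambda(y)+I(x,y)},
\]
so the covariance of $\bG(x)$ and $\bG(y)$ equals this probability times
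$1-e^{-I(x,y)}$. In particular it lies in $[0,I(x,y)]$. The average of $I$ over
all pairs is $V(\nu)$. Hence each Fourier coefficient of $\sigma(1-\bG)$ has
variance at most $V(\nu)$, and
\[
\E_{\bG}\bigl\|(\sigma(1-\bG)-\sigma e^{-\Lambda})\low\bigr\|_2^2\le M\,V(\nu).
\]
By Markov's inequality there is an outcome $G$ for which this squared norm, the
size, and the acceptance probability are each at most four times their
expectations. It remains to write
\[
\sigma e^{-\Lambda}-\sigma+\Lambda
=\sigma\,(e^{-\Lambda}-1+\Lambda)+(1-\sigma)\Lambda .
\]
The first summand lies between $0$ and $\Lambda^2$. By H\"older's inequality,
the second has $2$-norm at most $\Prob[\sigma=0]^{1/4}\|\Lambda\|_4$.
\end{proof}

\subsection{Steering the Low-Degree Coefficients}

By reweighting a random term, we can move the low-degree part of its profile a
short distance in any direction.

\begin{lemma}[Steering]\label{lem:steer}
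Let $t\le W\le L^2$, and let $r$ be a polynomial of degree at most $t$ with
$\|r\|_2\le M^{-2}$. There is an intensity $\nu_{W,r}$ whose profile $\Lambda$
satisfies
\[
\Lambda\low=(u^W)\low+r\qquad\text{and}\qquad 0\le\Lambda\le2u^W,
\]
and which has $V(\nu_{W,r})\le4\cdot2^{-W}$ and $Z(\nu_{W,r})\le2\cdot2^W$.
\end{lemma}

\begin{proof}
The map $p\mapsto(u^{W-t}p)\low$ is self-adjoint on the polynomials of degree at
most $t$. By Fact~\ref{fact:u} and \eqref{eq:sup}, its quadratic form satisfies
\[
\E[u^{W-t}p^2]\ge\tfrac12\bigl(\|p\|_2^2-N^{-10}\|p\|_\infty^2\bigr)
\ge\tfrac14\|p\|_2^2 .
\]
So there is a $p$ of degree at most $t$ with $(u^{W-t}p)\low=r$ and
$\|p\|_2\le4M^{-2}$. Expand it as
$p=\sum_{|U|\le t}c_U\prod_{i\in U}x_i$. M\"obius inversion and \eqref{eq:sup}
give $|c_U|\le2^t\|p\|_\infty\le4\cdot2^tM^{-3/2}$.

We define a weight $\kappa$ on $\{0,\dots,m\}^t$. On the tuple that lists the
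elements of $U$ in increasing order, followed by zeros, let
$\kappa:=1+\beta^t(m+1)^tc_U$. On all other tuples let $\kappa:=1$. Since
$(2\beta)^t\le2$ and $(m+1)^t\le M$, we have $|\kappa-1|\le8M^{-1/2}\le1$.

Let $\nu_{W,r}$ be the law of a random $W$-term, multiplied by the density
$\beta^{-W}\kappa(\bi_1,\dots,\bi_t)$. Its profile is
\[
\beta^{-W}\bigl((\beta u)^t+\beta^tp\bigr)(\beta u)^{W-t}=u^W+u^{W-t}p,
\]
whose low-degree part is as required. The remaining bounds follow from
$0\le\kappa\le2$, $\beta^{-W}\le2^W$ and Fact~\ref{fact:term}.
\end{proof}

\section{A Linear Profile via Random DNFs}\label{sec:profile}

In this section we prove that the linear function $\ell$ is very close to a
profile. The profile contains a constant multiple of $u^w$, to which we will
later apply Lemma~\ref{lem:steer}.

\begin{theorem}\label{thm:profile}
There are a number $c_0\in[1/2,1]$ and an intensity $\nu^\sharp$, with profile
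$\Lambda^\sharp$, such that
\[
\|c_0u^w+\Lambda^\sharp-\ell\|_2\le1/N .
\]
Moreover $\|\Lambda^\sharp\|_4\le3$, $V(\nu^\sharp)\le4w\,2^{-w}$ and
$Z(\nu^\sharp)\le2^{O(L\log L)}$.
\end{theorem}

Set
\[
a:=\lceil200\ln L\rceil,\qquad\alpha:=1/a,\qquad\alpha':=\alpha(1-1/w),
\]
and note that $(a+1)w\le L^2$. In terms of $v=u^{aw}$ we have the exact identity
\begin{equation}\label{eq:R}
\ell=u^wR(v),\qquad\text{where}\qquad
R(v):=2w\,v^{-\alpha'}-(2w-1)\,v^{-\alpha}.
\end{equation}
We first approximate $R$ by a nonnegative mixture of the constant function and
the functions $1-e^{-\mu v}$. We then realize the mixture by random formulas.

\subsection{A Nonnegative Mixture}

\begin{lemma}\label{lem:mixture}
There are $c_0\in[1/2,1]$ and a measurable function
$\widetilde\omega:(0,L^2]\to[\alpha/2,3\alpha/2]$ such that
\[
\widetilde R(v):=c_0+\int_0^{L^2}(1-e^{-\mu v})\,\widetilde\omega(\mu)\,
\frac{d\mu}{\mu}
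\]
satisfies $\widetilde R(1)=1$ and $|\widetilde R(v)-R(v)|\le N^{-2}$ for all
$v\in[1/2,2]$.
\end{lemma}

\begin{proof}
Let $H_\mu(y):=\mu^y/\Gamma(1+y)$. From
$v^{-1-y}=\int_0^\infty e^{-\mu v}H_\mu(y)\,d\mu$ and $2w\alpha'=(2w-2)\alpha$
we obtain
\[
R'(v)=\int_0^\infty e^{-\mu v}\,\omega(\mu)\,d\mu,\qquad
\omega(\mu):=\alpha\bigl((2w-1)H_\mu(\alpha)-(2w-2)H_\mu(\alpha')\bigr).
\]
The density $\omega$ is negative near zero, and the proof consists of repairing
this.

\paragraph{Estimating $\omega$.}
Since $H_\mu(0)=1$,
\[
\frac{\omega(\mu)}{\alpha}-1
=\bigl(H_\mu(\alpha)-H_\mu(0)\bigr)
+(2w-2)\bigl(H_\mu(\alpha)-H_\mu(\alpha')\bigr).
\]
On $[1,2]$ we have $\Gamma\ge1/2$ and $|\Gamma'/\Gamma|\le1$. Therefore
$|H_\mu'(y)|\le2\max\{1,\mu^\alpha\}(1+|\ln\mu|)$ for $y\in[0,\alpha]$. As
$(2w-2)(\alpha-\alpha')\le2\alpha$, it follows that
\begin{equation}\label{eq:omega}
\left|\frac{\omega(\mu)}{\alpha}-1\right|
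\le6\alpha\max\{1,\mu^\alpha\}\,(1+|\ln\mu|).
\end{equation}
For $L^{-3}\le\mu\le L^2$, the right-hand side is at most
$24e^{1/100}/200<1/4$. To treat smaller $\mu$, define
$\eta:=(\omega-\alpha)\mathbf 1_{(0,L^{-3})}$. By \eqref{eq:omega},
$\eta\in L^2[0,1]$ and
\[
\int_0^1|\eta|\,d\mu\le6\alpha^2L^{-3}(2+3\ln L)\le\alpha L^{-3}.
\]

\paragraph{Repairing $\omega$.}
Let $q$ be the orthogonal projection of $\eta$, in $L^2[0,1]$, onto the
polynomials of degree at most $L$. The $j$th orthonormal Legendre polynomial on
$[0,1]$ is bounded by $\sqrt{2j+1}$. So on $[0,1]$,
\[
|q|\le\sum_{j=0}^L(2j+1)\int_0^1|\eta|\,d\mu\le(L+1)^2\alpha L^{-3}\le\alpha/4 .
\]
On $(0,L^2]$ put $\widetilde\omega:=\omega-\eta+q\mathbf 1_{(0,1]}$. The bounds
above show that $\widetilde\omega$ takes values in $[\alpha/2,3\alpha/2]$. Choose
$c_0$ so that $\widetilde R(1)=1$. Then
\[
0\le1-c_0\le\frac{3\alpha}2\int_0^{L^2}\min\{1,\mu\}\,\frac{d\mu}\mu
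=\frac{3\alpha}2(1+2\ln L)\le\frac12 .
\]

\paragraph{Error Analysis.}
For $v\in[1/2,2]$,
\[
\widetilde R'(v)-R'(v)
=\int_0^1e^{-\mu v}(q-\eta)\,d\mu-\int_{L^2}^\infty e^{-\mu v}\omega\,d\mu .
\]
The function $q-\eta$ is orthogonal to all polynomials of degree at most $L$, and
$\int_0^1|q-\eta|\le1$. Subtracting from $e^{-\mu v}$ its degree-$L$ Taylor
polynomial in $\mu$, we see that the first integral is at most $2^{L+1}/(L+1)!$
in absolute value. The second is $e^{-\Omega(L^2)}$ by \eqref{eq:omega}. Their
sum is at most $N^{-2}$. Since $\widetilde R(1)=R(1)=1$, integrating from $1$ to
$v$ finishes the proof.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:profile}}

For $\mu>0$, let $\bD_\mu$ be the OR of independent random $(aw)$-terms whose
number is Poisson with mean $\mu\beta^{-aw}$. This is a Poissonized Talagrand
DNF. Let $\bT$ be an independent random $w$-term. Distributing $\bT$ over the
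terms of $\bD_\mu$ makes $\bT\wedge\bD_\mu$ a monotone DNF of the same size as
$\bD_\mu$. By Fact~\ref{fact:term}, for each fixed $x$,
\[
\Prob[(\bT\wedge\bD_\mu)(x)=1]
=(\beta u(x))^w\bigl(1-e^{-\mu v(x)}\bigr),\qquad v(x)=u(x)^{aw}.
\]
Let $\nu^\sharp$ be the restriction, to formulas with at least one term, of
\[
\beta^{-w}\int_0^{L^2}\mathrm{Law}(\bT\wedge\bD_\mu)\,
\widetilde\omega(\mu)\,\frac{d\mu}\mu .
\]
The formula $\bD_\mu$ is nonempty with probability at most
$\min\{1,\mu2^{aw}\}$, and
\[
\int_0^{L^2}\min\{1,\mu2^{aw}\}\,\widetilde\omega(\mu)\,\frac{d\mu}\mu
\le\frac{3\alpha}2\bigl(1+aw\ln2+2\ln L\bigr)\le2w .
\]
So $\nu^\sharp$ is finite. Since $\bT\wedge\bD_\mu\le\bT$ and $\bT$ is
independent of $\bD_\mu$, Fact~\ref{fact:term} gives
$V(\nu^\sharp)\le2^w\cdot2w\cdot2\cdot4^{-w}=4w\,2^{-w}$. Also
$Z(\nu^\sharp)\le2^w2^{aw}L^2=2^{O(L\log L)}$.

By construction, $c_0u^w+\Lambda^\sharp=u^w\widetilde R(v)$. The function
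$\widetilde R$ is nonnegative, increasing and concave on $[0,\infty)$, with
$\widetilde R(1)=1$. Hence $\widetilde R(v)\le1+v$, and Fact~\ref{fact:u} gives
\[
\|\Lambda^\sharp\|_4\le\|u^w\widetilde R(v)\|_4
\le\|u^w\|_4+\|u^{(a+1)w}\|_4\le3 .
\]
On $\Bulk$ we have $u^w\le2$ and $v\in[1/2,2]$. There,
$|u^w\widetilde R(v)-\ell|\le2N^{-2}$ by \eqref{eq:R} and
Lemma~\ref{lem:mixture}. By H\"older's inequality, the points outside $\Bulk$
contribute at most $(3+5L)N^{-10/4}$ to the $2$-norm. The total is at most
$1/N$.\qed

\section{Matching the Coefficients to High Precision}\label{sec:gadget}

We now prove Theorem~\ref{thm:gadget}.

\paragraph{Setting Parameters.}
For $0\le k\le L$ let
\[
\rho_k:=\rho_0M^{-3k}\qquad\text{and}\qquad
W_k:=\lceil\log_2(N/\rho_k)\rceil .
\]
Then $W_0=w$, $t\le W_k\le L^2$ and $N\le\rho_k2^{W_k}\le2N$.

We choose monotone DNFs $G_0,\dots,G_L$ in order. Let $\sigma_{-1}:=1$ and
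$\sigma_k:=\sigma_{k-1}(1-G_k)$. Round $j\ge1$ will subtract roughly
$\rho_ju^{W_j}$, so we measure the error after round $k$ by
\[
\mathcal E_k:=\Bigl(\sigma_k-\sigma^*-\sum_{j=k+1}^L\rho_ju^{W_j}\Bigr)\low .
\]

\begin{claim}\label{claim:rounds}
The formulas can be chosen so that for every $0\le k\le L$,
\[
\size(G_k)\le2^{O(L\log L)},\qquad\E[G_k]\le24\rho_k,\qquad
\|\mathcal E_k\|_2\le\rho_kM^{-5}.
\]
\end{claim}

\begin{proof}
We use induction on $k$. The intensity for round $0$ is
\[
\nu_0:=\rho_0\bigl(c_0\,\nu_{w,r_0}+\nu^\sharp\bigr),\qquad\text{where}\qquad
r_0:=-\frac1{c_0\rho_0}\sum_{j=1}^L\rho_j\,(u^{W_j})\low .
\]
Lemma~\ref{lem:steer} applies because $\|r_0\|_2\le8M^{-3}\le M^{-2}$. The
intensity for round $k\ge1$ is
\[
\nu_k:=\rho_k\,\nu_{W_k,r_k},\qquad\text{where}\qquad
r_k:=\mathcal E_{k-1}/\rho_k .
\]
Here $\|r_k\|_2\le M^3M^{-5}=M^{-2}$ by the inductive hypothesis.

Let $\Lambda_k$ be the profile of $\nu_k$. In every round, Fact~\ref{fact:u},
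Lemma~\ref{lem:steer} and Theorem~\ref{thm:profile} give
\[
\|\Lambda_k\|_4\le6\rho_k,\qquad
V(\nu_k)\le5w\rho_k2^{-W_k}\le5w\rho_k^2/N,\qquad
Z(\nu_k)\le2^{O(L\log L)} .
\]
For the last bound with $k\ge1$, note that $Z(\nu_k)\le2\rho_k2^{W_k}\le4N$.
Also $\Prob[\sigma_{k-1}=0]\le\sum_{j<k}24\rho_j\le48/N$.

Apply Lemma~\ref{lem:sample} to $\nu_k$ and $\sigma_{k-1}$ to obtain $G_k$. It
has the stated size and acceptance probability. Moreover, the function
$\Delta_k:=(\sigma_k-\sigma_{k-1}+\Lambda_k)\low$ satisfies
\begin{equation}\label{eq:Delta}
\|\Delta_k\|_2\le2\rho_k\sqrt{5wM/N}+36\rho_k^2+6\rho_k(48/N)^{1/4}
=O(\rho_kN^{-1/4}).
\end{equation}

\paragraph{Case 1: $k=0$.}
The choice of $r_0$ gives
\[
\Lambda_0\low=\rho_0(c_0u^w+\Lambda^\sharp)\low
-\sum_{j=1}^L\rho_j(u^{W_j})\low,
\]
and hence
\[
\mathcal E_0=\Delta_0+(1-\rho_0\ell-\sigma^*)\low
+\rho_0\,(\ell-c_0u^w-\Lambda^\sharp)\low .
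\]
The second summand has norm at most $25L^2\rho_0^2$, because
$|e^{-y}-1+y|\le y^2$ for $|y|\le1$. The third has norm at most $\rho_0/N$ by
Theorem~\ref{thm:profile}.

\paragraph{Case 2: $k\ge1$.}
Now $\Lambda_k\low=\rho_k(u^{W_k})\low+\mathcal E_{k-1}$, so
\[
\mathcal E_k=\Delta_k+\mathcal E_{k-1}+\rho_k(u^{W_k})\low-\Lambda_k\low
=\Delta_k .
\]

In both cases \eqref{eq:Delta} yields
$\|\mathcal E_k\|_2=O(\rho_kN^{-1/4})$, with a constant that does not depend on
$k$. This is at most $\rho_kN^{-1/8}=\rho_kM^{-5}$.
\end{proof}

\paragraph{Putting Everything Together.}
Let $g:=G_0\vee\dots\vee G_L$, so that $1-g=\sigma_L$. By
Claim~\ref{claim:rounds}, $g$ has size $2^{O(L\log L)}$ and $\E[g]\le48/N$.
Finally, since $t=o(L)$,
\[
\|(1-g-\sigma^*)\low\|_2=\|\mathcal E_L\|_2\le\rho_L\le N^{-3L/40}\le N^{-2t}.
\]
This proves Theorem~\ref{thm:gadget}.\qed

\part{Lower Bounds}

We now place copies of the gadget on the blocks of a hidden partition.
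Section~\ref{sec:hide} shows that a fixed query almost never notices the
partition, and Section~\ref{sec:lb} deduces the lower bounds.

\section{Hiding the Partition}\label{sec:hide}

Let $n:=Nm$. A permutation $\pi$ of $[n]$ defines ordered blocks
$B_1,\dots,B_N$, where $B_b=(\pi((b-1)m+1),\dots,\pi(bm))$. With $g$ from
Theorem~\ref{thm:gadget} and $\sigma:=1-g$, define
\[
f_\pi(x):=\bigvee_{b=1}^Ng(x_{B_b}),\qquad
F_\pi(x):=1-f_\pi(x)=\prod_{b=1}^N\sigma(x_{B_b}).
\]
Then $f_\pi$ is a monotone DNF of size $2^{O(L\log L)}$. We compare $F_\pi$ with
\[
\Psi(x):=\prod_{b=1}^N\sigma^*(x_{B_b})=\tfrac12\,e^{-\theta(2|x|-n)},
\qquad\text{where}\qquad\theta:=\frac{2w\rho_0}{m+2}\le\frac{5L}n .
\]
The function $\Psi$ does not depend on $\pi$. It is also nearly constant: by
$|e^y-1|\le|y|e^{|y|}$ and the Cauchy--Schwarz inequality,
\begin{equation}\label{eq:flat}
\E\bigl|\Psi-\tfrac12\bigr|
\le\tfrac12\,\theta\sqrt n\cdot\bigl(2e^{2\theta^2n}\bigr)^{1/2}
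=O(L/\sqrt n).
\end{equation}

\begin{theorem}\label{thm:hide}
For every $\psi:\zo^n\to\mathbb R$ and a uniformly random permutation $\bpi$,
\[
\E_{\bpi}\bigl[\langle\psi,F_{\bpi}-\Psi\rangle^2\bigr]
\le N^{-t/3}\,\|\psi\|_2^2 .
\]
\end{theorem}

\begin{proof}
We first make the match of coefficients exact. Let
$\widetilde\sigma:=\sigma-(\sigma-\sigma^*)\low$ and
$\widetilde F_\pi(x):=\prod_b\widetilde\sigma(x_{B_b})$. Then
$\widetilde\sigma\low=(\sigma^*)\low$ and
$\|\widetilde\sigma-\sigma\|_2\le N^{-2t}$. Norms multiply across disjoint
blocks, so replacing one factor at a time gives
\begin{equation}\label{eq:swap}
\|F_\pi-\widetilde F_\pi\|_2\le N\cdot N^{-2t}(1+N^{-2t})^N\le2N^{1-2t}.
\end{equation}

\paragraph{Large Sets.}
Let $\xi$ be either $\widetilde\sigma$ or $\sigma^*$. The two functions have the
same mean, which is at most $1+N^{-2t}$ in absolute value. Each has variance
$O(1/N)$, because $\Var[\sigma]\le48/N$ and $|\sigma^*-1|\le10L/N$. Let
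$\Xi(x):=\prod_b\xi(x_{B_b})$, and let $j(S)$ be the number of blocks that $S$
meets. Fourier coefficients multiply across blocks, so
\[
\sum_{S\subseteq[n]}2^{j(S)}\,\widehat\Xi(S)^2
=\bigl((\E\xi)^2+2\Var[\xi]\bigr)^N=O(1).
\]
Since $j(S)\ge|S|/m$, we conclude that
\begin{equation}\label{eq:tail}
\|\widetilde F_\pi-\Psi\|_2=O(1)\qquad\text{and}\qquad
\sum_{|S|>\sqrt N}\widehat{(\widetilde F_\pi-\Psi)}(S)^2
=O\bigl(2^{-\sqrt N/m}\bigr).
\end{equation}

\paragraph{Small Sets.}
Call $S$ \emph{crowded} if some block contains more than $t$ of its elements. If
$S$ is not crowded, then $\widetilde F_\pi$ and $\Psi$ have the same coefficient
at $S$. Any $t+1$ given variables all fall in a given block with probability at
most $N^{-(t+1)}$. So for $|S|\le\sqrt N$,
\begin{equation}\label{eq:crowd}
\Prob_{\bpi}[S\text{ is crowded}]
\le N\cdot|S|^{t+1}N^{-(t+1)}\le N^{(1-t)/2}.
\end{equation}

By \eqref{eq:swap}, \eqref{eq:tail} and the Cauchy--Schwarz inequality,
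\[
\langle\psi,F_\pi-\Psi\rangle^2
\le O\bigl(N^{2-4t}+2^{-\sqrt N/m}\bigr)\|\psi\|_2^2
+O(1)\sum_{\substack{|S|\le\sqrt N\\ S\text{ crowded}}}\widehat\psi(S)^2 .
\]
Taking expectations and using \eqref{eq:crowd} gives
$O(N^{(1-t)/2})\|\psi\|_2^2\le N^{-t/3}\|\psi\|_2^2$.
\end{proof}

\section{Statistical Query Lower Bounds}\label{sec:lb}

\begin{theorem}\label{thm:main}
Let $L$ be sufficiently large, let $n=2^LL^6$, and let
\[
Q:=N^{t/12}=n^{\Theta(\log n/\log\log n)} .
\]
Each $f_\pi$ is a monotone DNF over $n$ variables with $n^{O(\log\log n)}$
terms, and there is an oracle of tolerance $1/Q$ for each $f_\pi$ with the
following property. Any SQ algorithm that makes at most $Q$ queries to
$f_{\bpi}$ outputs, with probability at least $1-8/Q$ over $\bpi$ and its own
randomness, a hypothesis with error at least
\[
\frac12-O\!\left(\frac{\log n}{\sqrt n}\right).
\]
\end{theorem}

\begin{proof}
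For a query $\phi$ put $\psi_\phi(x):=\phi(x,0)-\phi(x,1)$, so that
$\|\psi_\phi\|_2\le2$. The true value of the query is
$\E[\phi(\bx,1)]+\langle\psi_\phi,F_\pi\rangle$. Define its \emph{default answer}
to be $\E[\phi(\bx,1)]+\langle\psi_\phi,\Psi\rangle$. The oracle returns the
default answer if it is within $1/Q$ of the true value, and otherwise returns the
true value.

Fix the randomness of the algorithm and run it on default answers, stopping it
if it attempts more than $Q$ queries. This produces queries
$\phi_1,\dots,\phi_k$ with $k\le Q$ and a hypothesis $h$ (arbitrary if the run
was stopped). None of these depends on $\bpi$. Apply Theorem~\ref{thm:hide} and
Markov's inequality to the $k+1$ functions
$\psi_{\phi_1},\dots,\psi_{\phi_k},2h-1$. Except with probability
\[
(Q+1)\cdot4Q^2N^{-t/3}\le8/Q,
\]
each of them has inner product at most $1/Q$ in absolute value with
$F_{\bpi}-\Psi$.

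When this happens, the actual run coincides with the default run, and its output
is $h$. Its error is
\begin{align*}
\E\bigl[hF_{\bpi}+(1-h)(1-F_{\bpi})\bigr]
&=\tfrac12+\bigl\langle2h-1,\,F_{\bpi}-\tfrac12\bigr\rangle\\
&\ge\tfrac12-\E\bigl|\Psi-\tfrac12\bigr|-1/Q .
\end{align*}
The theorem follows from \eqref{eq:flat}.
\end{proof}

\begin{corollary}\label{cor:size}
There is an absolute constant $c>0$ such that for all sufficiently large $s$ and
all $n\ge s$,
\[
\SQC\Bigl(n,\ s,\ \tfrac12-s^{-c/\log\log s}\Bigr)
\ \ge\ s^{\,c\log s/(\log\log s)^3}.
\]
In particular, the SQ complexity of learning to any constant error below $1/2$
is superpolynomial in $n$ whenever $s\le n$ and
$\log s=\omega\bigl(\sqrt{\log n}\,(\log\log n)^{3/2}\bigr)$.
\end{corollary}

\begin{proof}
Let $C$ be an absolute constant such that the size of $f_\pi$ and the number
$n_0=2^LL^6$ of its variables are both at most $2^{CL\log L}$. Take the largest
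$L$ with $2^{CL\log L}\le s$, so that $L=\Theta(\log s/\log\log s)$.

Regard $f_\pi$ as a formula over $n\ge n_0$ variables. A learner over $n$
variables yields a learner over $n_0$ variables: average each query, and the
final hypothesis, over the unused variables. This changes neither the values of
the queries nor the error. So Theorem~\ref{thm:main} applies, with
\[
\log Q=\Theta(L^2/\log L)=\Theta\bigl(\log^2s/(\log\log s)^3\bigr).
\]
The advantage it permits is $O(L/\sqrt{n_0})$, which is less than
$2^{-L/2}=s^{-\Theta(1/\log\log s)}$. This proves the first statement. Under the
hypothesis of the second, $\log Q=\omega(\log n)$.
\end{proof}

\end{document}
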